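# The transverse-to-vortex transition for domain walls in ferromagnetic strips

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study head-to-head domain walls that minimize the full three-dimensional micromagnetic energy in an infinite strip of width $w$ and thickness $t\le \ell$, where $\ell$ is the exchange length. We prove that for large $w/\ell$ the minimizers change topology at
$$wt\asymp \ell^2\,\ln(w/\ell)\,\ln\ln(w/\ell).$$
Below this scale every minimizer is continuous, nearly in-plane and vortex-free. Above it every minimizer contains vortices, and their number diverges.

## 1. Introduction

Let $\Omega=\mathbb R\times(0,w)\times(0,t)$, with coordinates $(x,y,z)$. The energy of a magnetization $m=(m',m_3):\Omega\to\mathbb S^2$ is
$$\mathcal E(m)=\ell^2\int_\Omega|\nabla m|^2+\int_{\mathbb R^3}|\nabla u_m|^2,\qquad \Delta u_m=\operatorname{div}(m1_\Omega).$$
A *wall* is a magnetization with $m-m_\infty\in H^1(\Omega)$, where $m_\infty=-\tanh(x/w)e_1$. It is *optimal* if it minimizes $\mathcal E$ among walls. The basic question about such walls is whether the optimal one is transverse, that is, vortex-free, or contains vortices.

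### Previous results

The transition between the two types was found numerically by McMichael and Donahue [MD]. Simulations place it near $wt=61\ell^2$ for widths up to about $100\ell$ [NTM, JRTF]. In wider strips they show walls with several vortices [EL].

Kühn [Kü] and Harutyunyan [Ha] proved that optimal walls become one-dimensional in very thin wires. Kühn also found the energy scaling in thick round wires, which does not determine the topology of the minimizers.

For strips, the strongest result is due to Morini, Muratov, Novaga and Slastikov [MMNS]. They characterize the transverse walls of reduced, $\mathbb S^1$-valued, two-dimensional models in the regime $wt\ln(\ell/t)\asymp\ell^2$, and they note that their setting excludes vortex walls. Related vortex-free regimes of bounded films are treated in [KS, IKu].

To my knowledge, it has not been proved that an optimal wall in any strip contains a vortex.

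### The result

**Definition.** A *vortex* of $m$ is a disc $B\Subset\mathbb R\times(0,w)$ such that $m$ is continuous near $\partial B\times[0,t]$, $|m_3|\le\frac12$ on that set, and $m'$ has nonzero winding number around $\partial B$.

**Theorem.** There are absolute constants $c_0,C_0,c_1,W_0>0$ with the following property. Let $0<t\le\ell$ and $w\ge W_0\ell$, and put
$$\lambda=\frac{wt}{\ell^2},\qquad \lambda_*=\ln\frac w\ell\cdot\ln\ln\frac w\ell .$$
Optimal walls exist, and:

**(A)** If $\lambda\le c_0\lambda_*$, every optimal wall is continuous on $\overline\Omega$ and satisfies $|m_3|\le\frac12$. In particular it has no vortex. Moreover $\sup|m_3|\to0$ as $w/\ell\to\infty$, uniformly in this range.

**(B)** If $\lambda\ge C_0\lambda_*$, every optimal wall has at least $c_1\sqrt{\ln\lambda\,\ln\ln\lambda}$ disjoint vortices.

The theorem locates the transition up to a constant factor, with no ansatz or model reduction. It also shows that the empirical law $wt\approx\text{const}\cdot\ell^2$ fails asymptotically. It does not give a sharp transition constant, and it does not address the symmetry of the transverse walls.

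### Method

In units of $\ell^2t$, a vortex costs about $\ln(w/\ell)$, and a Néel wall across the strip costs about $\lambda/\ln\lambda$. These balance at $\lambda\asymp\lambda_*$. This comparison is well known [IO2, CIM], but it yields neither half of the theorem. Near the threshold the total energy is that of an unbounded number of vortices, so an energy bound cannot exclude them. On the other hand, no topological constraint forces them.

For (A) we remove any given vortex by joining it to an edge with a very thin 360° Néel wall. Trading a vortex for such a wall is an idea of Ignat and Knüpfer [IKn]. Here it must be done inside an unknown three-dimensional minimizer.

For (B) we compare leading-order constants. A chain of vortices has energy at most $0.986$ in suitable units, while an optimal wall with few vortices would need at least $1.1$. The lower bound builds on the method of characteristics of DeSimone, Knüpfer and Otto [DKO] and Ignat and Otto [IO1]. We combine it with a weighted covering argument and a sharp estimate of the long-range field.

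## 2. Preliminaries

From now on lengths are measured in units of $w$. Set
$$\varepsilon=\ell/w,\qquad h=t/w,\qquad \mu=\ln(1/\varepsilon),\qquad\text{so that}\quad\lambda=h/\varepsilon^2,\quad h\le\varepsilon\le1/\lambda .$$
Thus $\Omega=\Sigma\times(0,h)$ with $\Sigma=\mathbb R\times(0,1)$. Fields on $\Omega$ are extended by zero when we compute charges or convolutions. A bar denotes the average over $z$. We write $\|f\|^2=\langle f,f\rangle=h^{-1}\int_\Omega|f|^2$ and $\|f\|_{H^1}=\|f\|+\|\nabla f\|$. The energy divided by $\ell^2t$ is
$$E(m)=\|\nabla m\|^2+S(m),\qquad S(f)=\frac1{h\varepsilon^2}\int_{\mathbb R^3}|\nabla u_f|^2\le\varepsilon^{-2}\|f\|^2 .$$
Let $S(\cdot,\cdot)$ be the associated bilinear form. For $A\subset\mathbb R^2$ put
$$G(m;A)=\frac1h\int_{(A\cap\Sigma)\times(0,h)}\big(|\nabla m|^2+\varepsilon^{-2}m_3^2\big).$$
We write $v=\overline{m'}$. Poincaré's inequality in $z$ gives
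$$1-|v|^2=\overline{|m'-v|^2}+\overline{m_3^2}\le\varepsilon^2\,\overline{|\partial_zm|^2}+\overline{m_3^2}.\tag{1}$$
Integrating the dipole kernel gives the following far-field bound:
$$|f|\le2,\ \ f=0\text{ over }B_{2\rho}(p)\quad\Longrightarrow\quad|\nabla u_f|\le Ch/\rho\ \text{ over }B_\rho(p).\tag{2}$$

On $\mathbb R$ and $\mathbb R^2$, $\|\cdot\|_q$ is the $L^q$ norm and $|\cdot|_{\pm1/2}$ is the $\dot H^{\pm1/2}$ norm. Recall that $|\phi|_{1/2}^2$ is the least Dirichlet energy of an extension of $\phi$ to the half-space, and that $|\phi|^2_{1/2}\le\|\phi\|_2\|\nabla\phi\|_2$. On $\mathbb R^2$, with $T_e\phi=\phi(\cdot+e)-\phi$,
$$|\phi|_{1/2}^2=\frac1{4\pi}\int\frac{\|T_e\phi\|_2^2}{|e|^3}\,de,\qquad|\phi|_{-1/2}^2=\frac1{2\pi}\iint\frac{\phi(p)\phi(q)}{|p-q|}\le C\|\phi\|_{4/3}^2.\tag{3}$$

Constants $c,C$ are absolute. We fix a radial mollifier $\varrho_\sigma$ supported in the disc $B_\sigma$.

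**Lemma 1.**

(a) If $f_3=0$, then $S(f)\le\frac\lambda2\,\overline{|\operatorname{div}f'|^2_{-1/2}}$.

(b) For $f,g\in H^1(\Omega;\mathbb R^3)$,
$$|S(f,g)-\varepsilon^{-2}\langle f_3,g_3\rangle|\le C\lambda|\ln h|\big(\|f\|\|f\|_{H^1}\|g\|\|g\|_{H^1}\big)^{1/2}.$$

(c) For a wall $m$ and $\phi\in C_c^\infty(\mathbb R^2)$,
$$\frac2\lambda S(m)\ge2\int_\Sigma v\cdot\nabla\phi-|\phi|_{1/2}^2-\frac h2\|\nabla\phi\|_2^2.$$

(d) For a wall $m$, $G(m;\Sigma)\le CE(m)$.

*Proof.* After Fourier transformation in $(x,y)$, the Newtonian kernel is $e^{-|k||z-z'|}/(2|k|)$. It is at most $1/(2|k|)$, which gives (a).

Differentiating this kernel twice shows that $f\mapsto\nabla u_f-f_3e_3$ has a kernel bounded by $C|k|e^{-|k||z-z'|}$. Its norm on $L^2(0,h)$ is at most $Ch\min(|k|,1/h)$. So the left side of (b) is at most $C\lambda[f][g]$, where $[f]^2=\int_{|e|>h}\overline{\|T_ef\|_2^2}\,|e|^{-3}de$. For $|e|\le1$ we have $\overline{\|T_ef\|_2^2}\le C|e|\|f\|\|f\|_{H^1}$, where the trace inequality is used within distance $|e|$ of the edges. This gives (b).

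For (c), use $\int|\nabla u_m|^2\ge2\int_\Omega m\cdot\nabla\Phi-\int|\nabla\Phi|^2$. Take $\Phi=h\phi/2$ for $0\le z\le h$, extended harmonically above and below.

For (d), let $\zeta\in H^1(\mathbb R^2)$ extend $\overline{m_3}$ by reflection and cutoff. Let $\omega(z)=z-h/2$ on $[0,h]$, decaying linearly to zero over a distance $\varepsilon$ outside. Test the equation for $u_m$ with $\zeta\omega$. In the term $\int_\Omega\omega\, m'\cdot\nabla\zeta$ we may replace $m'$ by $m'-v$. We obtain
$$\|\overline{m_3}\|^2\le C\varepsilon E^{1/2}\big(\|\zeta\|_2+\varepsilon\|\nabla\zeta\|_2\big)\le C\varepsilon E^{1/2}\big(\|\overline{m_3}\|+\varepsilon E^{1/2}\big).$$
Together with Poincaré's inequality in $z$, this gives (d). ∎

**Existence of optimal walls.** In this paragraph constants may depend on $\varepsilon$ and $h$. Along a minimizing sequence, let $a(x)$ be the cross-sectional mean of $m$. Test the equation for $u_m$ with $a_2(x)\psi(y,z)$, where $\psi\in C_c^\infty$ equals $y-\frac12$ on the cross-section. As in (d), this bounds $\|a_2\|_2$. By (d) and Poincaré's inequality,
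$$\int_{\mathbb R}\big(1-a_1^2+|a_1'|^2\big)\le C.$$
The function $\int_0^xa_1$ tends to $-\infty$ at both ends. Translate so that it is maximal at $x=0$.

A weak $H^1_{\rm loc}$ limit inherits the integral bound, so its $a_1$ tends to $1$ or $-1$ at each end. It also inherits $\int_0^xa_1\le0$, which forces $a_1(\pm\infty)=\mp1$. The limit is therefore a wall, and it is optimal by lower semicontinuity.

**Lemma 2.** For every $\kappa>0$ there is $\eta>0$ with the following property. Let $m$ be optimal, $p\in\overline\Sigma$ and $G(m;B_\varepsilon(p))\le\eta$. Then $m$ is continuous near $\{p\}\times[0,h]$, and there $|m-(a,0)|\le\kappa$, where $a$ is the mean of $v$ over $B_\varepsilon(p)\cap\Sigma$.

*Proof.* We use a case of Sharp's estimate [Sh, Theorem 1.2]. Suppose $-\Delta U=A\cdot\nabla U+F$ in the unit ball of $\mathbb R^3$, with $A$ antisymmetric, and suppose $\rho^{-1}\int_{B_\rho}(|A|^2+|\nabla U|^2)$ is below a universal constant on all balls. Then $\|\nabla U\|_{L^4(B_{1/2})}\le C(\|U\|_{L^1}+\|F\|_{L^2})$.

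Rescale so that $\varepsilon=1$ and the thickness is $h\le1$. Extend $m$ to $\mathbb R^3$ by even reflections in the faces. Let $F$ be the even extension of $(m\cdot\nabla u_m)m-\nabla u_m$. Outer and inner variations give
$$-\Delta m=|\nabla m|^2m+F,\qquad\int(2\partial_im\cdot\partial_jm-|\nabla m|^2\delta_{ij})\partial_iX_j=2\int F\cdot(X\cdot\nabla)m .$$
The second identity holds for every test field $X$, because summing $X$ over the reflection group produces a field tangent to the faces.

Let $B$ be a unit ball centered on $\{p\}\times[0,h]$. By periodicity, $\int_B(|\nabla m|^2+|m-(a,0)|^2)\le C\eta$. Split $m$ into its part over $B_2(p)$ and the rest. Using $\int|\nabla u_f|^2\le\int|f|^2$ for the first part and (2) for the second, we get $\|F\|_{L^2(B)}\le C$.

Radial fields $X$ show that
$$\rho\mapsto\Big(\rho^{-1}\int_{B_\rho(q)}|\nabla m|^2\Big)^{1/2}+2\rho^{1/2}\|F\|_{L^2(B)}$$
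is nondecreasing while $B_\rho(q)\subset B$. For $\rho\le\sigma$ and $q\in\frac12B$ it is therefore at most $C(\eta/\sigma)^{1/2}+C\sigma^{1/2}$. Fix $\sigma$ small, and then $\eta$ small. Sharp's estimate applies on balls of radius $\sigma/2$, with $A_{ij}=m_i\nabla m_j-m_j\nabla m_i$. It gives a universal Hölder bound, and the $L^2$ smallness of $m-(a,0)$ completes the proof. ∎

**The Néel profile.** For small $\delta>0$ let
$$\Psi(\xi)=\Big(1-\frac{\ln(1+\xi^2/\delta^2)}{\ln(1+1/\delta^2)}\Big)_+ .$$
This function is supported in $[-1,1]$, with $\Psi(0)=1$ and $|\Psi'|\le1/\delta$. Its radial extension to the half-plane has Dirichlet energy
$$\pi\int_0^1\Psi'(\xi)^2\,\xi\,d\xi\le\frac\pi{\ln(1/\delta)}.\tag{4}$$

## 3. Below the threshold: proof of (A)

In this section $\lambda\le c_0\mu\ln\mu$ with $c_0\le1$, the wall $m$ is optimal, and $o(\cdot)$ refers to $\mu\to\infty$. Constants do not depend on $c_0$. Since $h=\lambda\varepsilon^2$, we have $\lambda|\ln h|\le\mu^3$. We write $R_\theta$ for the rotation by $\theta$ about $e_3$.

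Consider the in-plane field with angle $\frac\pi2+\arctan(\sinh\pi x/\sin\pi y)$, which appears in [MMNS]. It is tangent to the edges and its divergence lies in $L^{4/3}$. So its stray-field energy is at most $C\lambda$. Multiply its angle by $\min(1,r/\varepsilon)$, where $r$ is the distance to its two singular points. The result is a wall of energy at most $C(\lambda+\mu)$. Hence
$$E(m)+G(m;\Sigma)\le C\mu\ln\mu.\tag{5}$$

### 3.1. Small discs

Call a disc $B=B_\rho(p)$ *admissible* if $\varepsilon^{1/2}\le\rho\le\mu^{-20}$ and either $\overline B\subset\Sigma$ or $p\in\partial\Sigma$. With $\phi$ the polar angle on $\partial B\cap\Sigma$, put
$$K(g;B)=\int\overline{|\partial_\phi g|^2+\rho^2|\partial_zg|^2+\rho^2\varepsilon^{-2}g_3^2}\;d\phi .$$
Suppose $|g|=1$ over $\partial B$ and $K=K(g;B)\le\mu$. By (1), $\int(1-|\overline{g'}|^2)\,d\phi\le\varepsilon K$. The one-dimensional inequality
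$$\|F\|_\infty^2\le C\|F\|_{L^2}\|F\|_{H^1}\tag{6}$$
then shows that $|\overline{g'}|\ge\frac34$ on $\partial B\cap\Sigma$. Let $\deg(g;B)$ be the winding number of $\overline{g'}$ if $\overline B\subset\Sigma$, and zero if $p\in\partial\Sigma$.

**Lemma 3 (locality).** Let $g,\tilde g\in m_\infty+H^1$ satisfy $|g|,|\tilde g|\le1$ and $\|\nabla g\|,\|\nabla\tilde g\|\le\mu$. If they differ only over an admissible disc $B$, then
$$E(\tilde g)-E(g)=G(\tilde g;B)-G(g;B)+o(1).$$

*Proof.* Let $f=\tilde g-g$, and let $\zeta$ be a cutoff between $B_2(p)$ and $B_3(p)$. By (2), $|S(f,(1-\zeta)(g+\tilde g))|\le C\lambda\rho^2$. By Lemma 1(b), $S(f,\zeta(g+\tilde g))$ differs from $\varepsilon^{-2}\langle f_3,g_3+\tilde g_3\rangle$ by at most $C\mu^4\rho^{1/2}$. ∎

**Lemma 4 (filling).** Let $B$ be admissible. Let $g$ be $\mathbb S^2$-valued over $\partial B\cap\Sigma$, with $K=K(g;B)\le\mu$ and $\deg(g;B)=0$. Then $g$ has an $\mathbb S^2$-valued extension $\tilde g$ with $G(\tilde g;B)\le CK$.

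*Proof.* Let $\theta(\phi)$ be a single-valued angle of $\overline{g'}$, and let $\theta_0$ be its mean. Then $\int|\partial_\phi\theta|^2\le CK$. The map $q=R_{-\theta}g$ satisfies, by (1),
$$\int\overline{|q-e_1|^2}\,d\phi=2\int(1-|\overline{g'}|)\,d\phi\le2\varepsilon^2\rho^{-2}K .$$
In polar coordinates set $\Theta=\theta_0+\frac r\rho(\theta-\theta_0)$ and $Q=e_1+\frac r\rho(q-e_1)$. Over $B$ we then have
$$\|\nabla\Theta\|^2+\|\nabla Q\|^2+\varepsilon^{-2}\|Q-e_1\|^2\le CK.$$

We project to the sphere by the averaging argument of [HKL]. For $|a|\le\frac12$ let $\Pi_a$ be the retraction onto $\mathbb S^2$ along rays from $a$. We have $|\nabla\Pi_a(\xi)|^2\le C|\xi-a|^{-2}$, which is integrable in $a$. So some $a$ satisfies $\|\nabla(\Pi_aQ)\|\le C\|\nabla Q\|$. Also $|\Pi_aQ-e_1|\le C|Q-e_1|$. Take $\tilde g=R_\Theta\Pi_aQ$. ∎

By minimality, Lemmas 3 and 4 give, for admissible $B$,
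$$K(m;B)\le\mu,\quad\deg(m;B)=0\quad\Longrightarrow\quad G(m;B)\le CK(m;B)+o(1).\tag{7}$$

The next lemma is a weak form of the Ginzburg–Landau lower bound of Jerrard [J] and Sandier [Sa].

**Lemma 5.** Let $B$ be admissible, with $\rho\ge\varepsilon^{1/4}$, $K=K(m;B)\le\mu$ and $d=\deg(m;B)$. Then $c|d|\mu\le G(m;B)+K+1$.

*Proof.* Assume $d\ne0$. Extend $v|_B$ to $2B$ by making it constant along rays, and cut it off in $3B$. Then $\|\nabla v\|_2^2\le G(m;B)+C(K+1)$.

For $\varepsilon^{1/2}\le\sigma\le\varepsilon^{1/3}$ let $v_\sigma=\varrho_\sigma*v$. On $\partial(\frac32B)$ we have $|v_\sigma-v|\le C(K\sigma/\rho)^{1/2}=o(1)$, so $v_\sigma$ has winding number $d$ there. Since $|\nabla v_\sigma|\le C/\sigma$, the area formula shows that $\{|v_\sigma|<\frac12\}\cap\frac32B$ has measure at least $c|d|\sigma^2$. By (1) and (5), $\{|v|<\frac34\}\cap2B$ has measure $o(\sigma^2)$. Hence $\|v-v_\sigma\|_2^2\ge c|d|\sigma^2$.

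Finally, Plancherel's theorem gives $\int_0^\infty\|v-v_\sigma\|_2^2\,\sigma^{-3}d\sigma\le C\|\nabla v\|_2^2$. ∎

### 3.2. Removing a vortex

**Proposition 6.** Let $c_0$ be small and $\mu$ large, and put $M=\mu^{1/20}$. If $B=B_\rho(p)$ is admissible, $e^{-3M}\le\rho\le e^{-M}$ and $K(m;B)\le\mu^{0.96}$, then $\deg(m;B)=0$.

*Proof.* Suppose $D=|\deg(m;B)|\ge1$. By Lemma 5 and (5),
$$G(m;B)\ge cD\mu,\qquad D\le C\ln\mu.\tag{8}$$
Set $\delta=\mu^{-0.01}$ and $b=\mu^{-0.75}$.

**Step 1: a 360° wall on an arbitrary background.** Let $H(\xi)=\frac12+\frac12\operatorname{sgn}(\xi)(1-\Psi(\xi))$. Given an angle $\alpha$, choose $\beta\in[0,\pi]$ with $\alpha+\beta\in\pi\mathbb Z$. Set
$$\varphi(\alpha,\xi)=\sum_{j=0}^{D-1}\Big[2\beta H(\xi-10j-\beta)+2(\pi-\beta)H(\xi-10j-\beta-\pi)\Big].$$
The choices $\beta=0$ and $\beta=\pi$ give the same function. So $\varphi$ is $\pi$-periodic in $\alpha$, and it is $C/\delta$-Lipschitz. It equals $0$ for $\xi\le-10D$ and $2\pi D$ for $\xi\ge10D$.

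The $2D$ transitions occupy disjoint intervals. On the one centered at $\xi_0$,
$$\alpha+\varphi\in\pi\mathbb Z+\beta'\operatorname{sgn}(\xi-\xi_0)\big(1-\Psi(\xi-\xi_0)\big),\qquad\beta'\in\{\beta,\pi-\beta\}.$$
Since the cosine is even, $\cos(\alpha+\varphi)-\cos\alpha$ is there a $\pi$-Lipschitz function of $\Psi(\xi-\xi_0)$. It vanishes outside the transitions. Extending each bump radially and using (4), we get
$$\big|\cos(\alpha+\varphi(\alpha,\cdot))-\cos\alpha\big|_{1/2}^2\le CD/\ln\mu\qquad\text{for every }\alpha.\tag{9}$$

Given a horizontal unit vector $\nu$, define $\Phi(a,\xi)=R_{\varphi(\alpha,\xi)}a$ for $|a|\le1$, where $\alpha$ is the angle from $\nu$ to $a'$. The map $\Phi$ is $C/\delta$-Lipschitz, including at $a'=0$. It preserves $|a|$ and $a_3$, and it equals $a$ for $|\xi|\ge10D$.

**Step 2: inserting the wall.** Join $p$ by a segment to a point $q$ on the farther edge, with $|q_1-p_1|\le\frac14$. Its length $l$ lies in $[\frac12,2]$. Let $\tau$ be the coordinate along the segment and $\sigma$ the coordinate along its normal $\nu$. Put
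$$\hat\tau=\min(\tau,l-\tau),\qquad\xi=\frac\sigma{b\hat\tau},\qquad Z=\{0<\tau<l,\ |\xi|\le10D\},\qquad Y=Z\cup B_\rho(q).$$
Thus $Z$ is a thin rhombus.

Define $m^*=\Phi(m,\xi)$ over $Z\setminus B_\rho(q)$, and $m^*=m$ outside $Y$. In the half-disc $B_\rho(q)\cap\Sigma$, extend $\varphi$ by $0$ and $2\pi D$ on the two sides of $Z$. There, let $m^*$ be $m$ rotated by the angle $\varphi\,|\cdot-q|/\rho$. Finally let
$$f=\min(1,|\cdot-p|/\rho)\,(m^*-m),\qquad g=m+f.$$
Then $f_3=0$ and $|g|\le1$, with $|g|=1$ outside $B$.

Over $\partial B$ we have
$$K(g;B)\le C\delta^{-2}(\mu^{0.96}+D/b)\le C\mu^{0.98}.$$
By (1), (6) and the Lipschitz bound, $\overline{g'}$ is uniformly close to $\Phi((v,0),\xi)'$ on $\partial B\cap Z$. So its winding number differs from that of $v$ by $\pm D$. We orient $\nu$ so that $\deg(g;B)=0$.

There are at least $c/(bD)$ choices of $q$ with disjoint sets $Y$. By (5), at least $\mu^{0.74}$ of them satisfy $G(m;Y)\le\mu^{0.26}$. We keep only these.

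On $Z$ we have $|\nabla\xi|\le C/(b\hat\tau)$ and $|\partial_\tau\xi|\le CD/\hat\tau$. The cross-section of $Z$ has length $20Db\hat\tau$. Therefore
$$\|\nabla f\|^2\le C\delta^{-2}\big(\mu^{0.26}+Db^{-1}\ln(1/\rho)\big)=o(\mu^{0.83}),\qquad\|\nabla g\|^2\le\|\nabla m\|^2+o(\mu).\tag{10}$$

**Step 3: the self-energy of the wall.** Write $f=f^0+f^1$ with $f^0=\chi(\tau)f$. Here $\chi$ is a cutoff equal to $0$ for $\hat\tau\le\rho$ and to $1$ for $\hat\tau\ge2\rho$. Since $\|f^1\|\le C\rho$ and $\|f^1\|_{H^1}\le\mu$, Lemma 1(b) gives $S(f^1)=o(1)$. The bounds of Step 2 give
$$\|f^0\|^2\le\mu^{-0.74},\qquad\|\partial_\tau f^0\|^2\le\mu^{0.29},\qquad\|\nabla f^0\|^2\le\mu^{0.83}.\tag{11}$$
The field $f^0$ vanishes near the edges. Apply Lemma 1(a) and the inequality $k_i^2/|k|\le|k_i|$:
$$S(f^0)\le\lambda\,\overline{\int|f^0(\tau,\cdot,z)\cdot\nu|_{1/2}^2\,d\tau}+\lambda\|f^0\|\|\partial_\tau f^0\|.$$
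The last term is $o(\mu)$ by (11).

Fix $(\tau,z)$, let $J$ be the corresponding cross-section of $Z$, and put $\omega^2=|J|\int_J|\partial_\sigma m|^2$. In $(\Phi(m,\xi)-m)\cdot\nu$, freeze $m$ at its value at the midpoint of $J$. The frozen function obeys the bound (9), because $|\cdot|_{1/2}$ is scale invariant on $\mathbb R$. The error $e$ made by freezing vanishes at the ends of $J$ and satisfies
$$\|e\|_\infty\le C\omega/\delta,\qquad|J|^{1/2}\|\partial_\sigma e\|_2\le C(\omega+D)/\delta .$$
Hence $|e|_{1/2}^2\le C\delta^{-2}\omega(\omega+D)$. Also $\overline{\int\omega^2d\tau}\le CDb\,\mu^{0.26}\le\mu^{-0.48}$. We conclude that
$$S(f)\le CD\lambda/\ln\mu+o(\mu)\le Cc_0D\mu+o(\mu).\tag{12}$$

**Step 4: the interaction with $m$.** Let $f_{\rm av}$ be the average of $f$ over the retained choices of $q$. The supports are disjoint, so Lemma 1(a) and (11) give
$$S(f^0_{\rm av})\le\lambda\|f^0_{\rm av}\|\|\nabla f^0_{\rm av}\|\le\lambda\,\mu^{-0.74}\mu^{-0.37}\mu^{0.415}\le\mu^{0.4}.$$
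By convexity, $S(f^1_{\rm av})=o(1)$. By (5) and Cauchy–Schwarz, $|S(m,f_{\rm av})|=o(\mu)$. Since $S(m,\cdot)$ is linear, some choice of $q$ has $S(m,f)\le o(\mu)$. For this choice, (10) and (12) yield
$$E(g)\le E(m)+Cc_0D\mu+o(\mu).$$

**Step 5: removing the core.** Use Lemma 4 to replace $g$ over $B$. This gives a wall $\tilde g$ with $G(\tilde g;B)=o(\mu)$. On the other hand, $G(g;B)\ge G(m;B)-G(m;Y)$. By Lemma 3 and (8),
$$E(\tilde g)\le E(m)+Cc_0D\mu-cD\mu+o(\mu).$$
For small $c_0$ this contradicts minimality. ∎

### 3.3. Conclusion of the proof of (A)

Fix $p\in\overline\Sigma$. Suppose $T\ge2$ and $\varepsilon^{1/2}\le\rho_0\le e^{-2T}\mu^{-20}$. Then there is an admissible disc $B\supset B_{\rho_0}(p)$, of radius at most $e^{2T}\rho_0$, such that
$$K(m;B)\le\frac CT\,G\big(m;B_{2e^{2T}\rho_0}(p)\big).$$
Indeed, if $\operatorname{dist}(p,\partial\Sigma)>e^T\rho_0$, center the disc at $p$ and average over radii in $(\rho_0,e^T\rho_0)$ with weight $d\rho/\rho$. Otherwise center it at the nearest edge point and use radii in $(2e^T\rho_0,e^{2T}\rho_0)$.

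First take $T=M$ and $\rho_0=e^{-3M}$. By (5), $K(m;B)\le\mu^{0.96}$. Proposition 6 and (7) give
$$G(m;B_{e^{-3M}}(p))\le C\mu^{0.96}.$$

Next take $T=\mu/8$ and $\rho_0=\varepsilon^{1/2}$. Now $K(m;B)\le C\mu^{-0.04}$, which forces the degree to vanish. By (7), $G(m;B_\varepsilon(p))=o(1)$ uniformly in $p$.

Lemma 2 shows that $m$ is continuous and $\sup|m_3|=o(1)$. Thus $m'$ does not vanish on the simply connected set $\overline\Omega$, and there is no vortex. ∎

## 4. A chain of vortices

In Sections 4 and 5, $o(\cdot)$ refers to $\lambda\to\infty$, and
$$\Lambda=\ln\lambda,\qquad\mathfrak e=\lambda\sqrt{\frac{\ln\Lambda}{2\Lambda}},\qquad c_*=1-\frac1{\sqrt2},\qquad W_*=2\sqrt2\,c_*^2=3\sqrt2-4 .$$
Note that $2\sqrt{W_*}<0.986$.

**Proposition 7.** $\ \min E\le\big(2\sqrt{W_*}+o(1)+C\mu\Lambda/\lambda\big)\,\mathfrak e$.

*Proof.* Let $L$ be an even integer nearest to $\pi^{-1}\sqrt{2\Lambda\ln\Lambda/W_*}$. Let $\delta=\Lambda^{10}/\lambda$, so that $\ln(1/\delta)=(1+o(1))\Lambda$.

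**Step 1: domains.** We use a slowly modulated version of the classical diamond pattern. For $0\le j\le L$ let $P_j=(j,y_j)$, where $y_j=1-j/L$ for even $j$ and $y_j=j/L$ for odd $j$. For $0\le j<L$ let
$$P_j^-=\Big(j+\frac{y_j}{y_j+y_{j+1}},\,0\Big),\qquad P_j^+=\Big(j+\frac{1-y_j}{2-y_j-y_{j+1}},\,1\Big).$$
Let $Q_j$ be the quadrilateral $P_jP_j^-P_{j+1}P_j^+$. It lies in the $j$-th cell $[j,j+1]\times[0,1]$, and it is a triangle for $j=0$ and $j=L-1$.

Define a planar unit field $n$ as follows:

- $n=(-1)^je_2$ in $Q_j$;
- $n=(-1)^je_1$ in the component of $\Sigma\setminus\bigcup Q_i$ below $P_j$;
- $n=-(-1)^je_1$ in the component above $P_j$.

Then $n=e_1$ for $x<0$ and $n=-e_1$ for $x>L$. The field is tangent to the edges, and its flux through $\{x=j\}$ is $1-2j/L$.

Since $y_j+y_{j+1}=1\pm1/L$, the sides of the $Q_j$ have slopes $\pm1+O(1/L)$. Their total length is $2\sqrt2L+O(1)$. On the two sides of each such segment, $n$ makes angles $\alpha+\pi/4$ and $\alpha-\pi/4$ with a unit normal $\nu$, where $|\alpha|\le C/L$.

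**Step 2: Néel walls.** Let $b_j=c\min(j+1,L-j)/L$ with $c$ small. Around each side of $Q_j$, use coordinates $\tau,\sigma,\hat\tau$ as in Section 3.2 and put $\xi=\sigma/(b_j\hat\tau)$.

The rhombi $\{|\xi|<1\}$ are disjoint and lie in their own cells. Indeed, the quadrilaterals have nearly right angles and sides of length at least $b_j/(2c)$. In the two triangles, all angles are at least a fixed multiple of $1/L$.

In each rhombus, redefine the angle from $\nu$ to $n$ to be
$$\Theta(\xi)=\pm\vartheta(\xi)+\alpha|\xi|,\qquad\vartheta(\xi)=\operatorname{sgn}(\xi)\arccos\big(2^{-1/2}+c_*\Psi(\xi)\big).$$
The sign is chosen to match the neighboring domains. From $|\vartheta'|\le C|\Psi'|/\sqrt{1-\Psi}$ we get $|\vartheta'|\le C/(|\xi|+\delta)$ everywhere, and $|\xi\vartheta'|\le C/\Lambda$ for $|\xi|\ge\sqrt\delta$. Consequently
$$\int_{-1}^1\Theta'^2\le\frac C\delta,\qquad|(\cos\Theta-c_*\Psi)'|\le\frac CL,\qquad\|\xi\Theta'\|_{L^{4/3}(-1,1)}\le\frac CL.\tag{13}$$

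Let $F=c_*\Psi(\xi)\nu$ in the rhombi and $F=0$ elsewhere. Write $\operatorname{div}(n1_\Sigma)=\operatorname{div}F+q$. Then $q$ is a function supported in the rhombi, and
$$|q|\le\frac C{Lb_j\hat\tau}+\frac{C|\xi\Theta'|}{\hat\tau}.$$
By (13) and the values of the flux, its restriction $q_j$ to the $j$-th cell satisfies
$$\|q_j\|_{4/3}\le Cb_j^{-1/4}/L,\qquad\int q_j=-2/L.\tag{14}$$

**Step 3: the stray field.** Let $\phi$ be a test function, extended harmonically to $z>0$. Over each cross-section of a rhombus, consider the vertical half-disc with that diameter. On it let $U=c_*\Psi(\sqrt{\sigma^2+z^2}/(b_j\hat\tau))$. Stokes' theorem gives
$$\Big|\int F\cdot\nabla\phi\,d\sigma\Big|\le\iint|\nabla_{\sigma,z}U|\,|\nabla\phi|\,d\sigma\,dz.$$
These half-discs are disjoint. Integrate in $\tau$, sum over the sides, and use Cauchy–Schwarz and (4). By duality,
$$|\operatorname{div}F|_{-1/2}^2\le(1+o(1))\,\pi W_*L/\Lambda .$$

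Next we estimate $q$ by (3) and (14). Equal or adjacent cells contribute at most $C\sum_j\|q_j\|_{4/3}^2\le C/L$. For other cells $i,j$ the kernel is $|i-j|^{-1}+O(|i-j|^{-2})$, and the error term again contributes at most $C/L$. Therefore
$$|q|_{-1/2}^2\le\frac1{2\pi}\cdot\frac4{L^2}\sum_{i\ne j}\frac1{|i-j|}+\frac CL\le\frac{4\ln L}{\pi L}+\frac CL.$$

For the cross term, $\Psi\le C\Lambda^{-1}\ln(1/|\xi|)$ gives $\|F\|_4\le CL^{1/4}/\Lambda$, and (14) gives $\|q\|_{4/3}\le CL^{-1/4}$. The Riesz transforms are bounded on $L^4$, so the cross term is at most $C/\Lambda$. Altogether,
$$\frac\lambda2|\operatorname{div}(n1_\Sigma)|_{-1/2}^2\le(1+o(1))\frac\lambda2\Big(\frac{\pi W_*L}\Lambda+\frac{2\ln\Lambda}{\pi L}\Big)=\big(2\sqrt{W_*}+o(1)\big)\mathfrak e.\tag{15}$$

**Step 4: cores.** Let $r$ be the distance to the set of vertices, of which there are $O(L)$. Let $\rho=\lambda^{-4}$.

Near each vertex, the angle of $n$ is a bounded function $\theta$ of the polar angle. The polar angle ranges over an interval of length $2\pi$, or of length $\pi$ at an edge. We have $|\theta'|\le CL/\delta$ and $\int\theta'^2\le CL/\delta$. For $r\le\rho$, replace $\theta$ by the affine function with the same end values. Interpolate linearly in $r$ for $\rho\le r\le2\rho$.

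The new field $\tilde n$ is still tangent to the edges, and $\|\operatorname{div}(\tilde n-n)\|_{4/3}\le CL^2\rho^{1/2}/\delta\le CL^2/\lambda$. So (15) holds for $\tilde n$. Moreover $|\nabla\tilde n|\le C/r$ for $r<\rho$, and by (13),
$$\int_{r>\rho}|\nabla\tilde n|^2\le CL^2\Lambda/\delta=o(\mathfrak e).$$

Finally put $m=(\tilde n\sin\psi,\cos\psi)$ with $\psi=\frac\pi2\min(1,r/\varepsilon)$. This is a wall. It satisfies $\|\nabla m\|^2\le o(\mathfrak e)+CL\mu$ and $S(m-\tilde n)\le CL=o(\mathfrak e)$. Since $L\le C\mathfrak e\Lambda/\lambda$, Lemma 1(a) and (15) complete the proof. ∎

## 5. A lower bound in terms of the number of vortices

**Proposition 8.** Let $\lambda$ be large, and let $m$ be an optimal wall with $E(m)\le\mathfrak e$. Then $m$ has $\mathcal N$ disjoint vortices, where
$$S(m)\ge1.1\,\mathfrak e-C(\mathcal N+1)\lambda/\Lambda .$$

*Proof.* Fix a small $\kappa>0$, and let $\lambda$ be large depending on $\kappa$. Constants $C$ do not depend on $\kappa$, while constants $C_\kappa$ may.

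**Step 1: coarse graining.** Put $r=1/\lambda\ge\varepsilon$ and $\Sigma_r=\mathbb R\times[r,1-r]$. Let $V_\sigma=\varrho_\sigma*(v1_\Sigma)$ and $V=V_r$. By (1) and Poincaré's inequality,
$$0\le1-|V_\sigma(p)|^2\le CG(m;B_r(p))\qquad(p\in\Sigma_r,\ \varepsilon\le\sigma\le r).\tag{16}$$

Call $p$ *bad* if $G(m;B_r(p))\ge\eta$, where $\eta=\eta(\kappa)$ is small. By Lemma 1(d), the bad set is covered by at most $C\mathfrak e/\eta$ open discs of radius $3r$. Merge discs whose closures meet, adding their radii. We obtain discs $B_i$ with disjoint closures and total radius at most $C_\kappa\mathfrak e/\lambda=o(1)$. After a slight enlargement, none is tangent to $\partial\Sigma_r$. By (16), $|V|\ge1-\kappa$ on $\Sigma_r\setminus\bigcup B_i$.

Call $B_i$ *essential* if it lies in $\Sigma_r$ and $V$ has nonzero winding number on $\partial B_i$. Let $\mathcal N$ be the number of essential discs.

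Each essential disc is a vortex of $m$. Indeed, on $\partial B_i$ the fields $V_\sigma$ form a nonvanishing homotopy from $V$ to $V_\varepsilon$. By Lemma 2 and Poincaré's inequality, $m$ is continuous there and within $\frac1{10}$ of $(V_\varepsilon,0)$.

If $B_i$ is not essential, let $Z_i=\overline{B_i}$. If it is essential, let $Z_i$ be the product of the $x$-projection of $\overline{B_i}$ with $[0,1]$. The sets $Z_i$ have horizontal width $o(1)$ and total perimeter at most $C(\mathcal N+1)$.

The unit field $V/|V|$ extends continuously across the non-essential discs within $\Sigma_r$. It then has a continuous angle on each of the simply connected pieces between the rectangles $Z_i$. Interpolate this angle across the rectangles and approximate it uniformly by a smooth function. We obtain a smooth field $\nu:\mathbb R^2\to\mathbb S^1$ with
$$V\cdot\nu\ge1-2\kappa\quad\text{on }\Sigma_r\setminus\textstyle\bigcup Z_i.\tag{17}$$
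Since $V\to\mp e_1$ uniformly in $\Sigma_r$ as $x\to\pm\infty$, we may take $\nu=\mp e_1$ for large $\pm x$.

**Step 2: duality and the flux.** Define
$$\mathcal L(\phi)=\int V\cdot\nabla\phi,\qquad\mathcal Q(\phi)=|\varrho_r*\phi|_{1/2}^2+\frac h2\|\nabla\varrho_r*\phi\|_2^2 .$$
Since $h\le r$, the Fourier multiplier of $\mathcal Q$ is at most $C|k|$. For compactly supported $\phi\in BV$, Lemma 1(c) gives
$$2S(m)/\lambda\ge2\mathcal L(\phi)-\mathcal Q(\phi).\tag{18}$$

Let $s(x)=\int_{\mathbb R}V_1(x,y)\,dy$. Then $|s|\le1$, $s'\in L^2$ and $s(\pm\infty)=\mp1$. By density, we may add to $\phi$ in (18) a function $a(x)\zeta(y)$, where $a\in H^1(\mathbb R)$ and $\zeta$ is a Lipschitz cutoff equal to $1$ on $[-r,1+r]$. For such a function, $\mathcal L=-\int s'a$.

Let $\omega_\sigma$ be an even mollifier on $\mathbb R$ supported in $[-\sigma,\sigma]$. Put
$$s_\kappa=\omega_\kappa*s,\qquad R=\sqrt\Lambda/\ln\Lambda,\qquad\tilde s=\omega_R*s_\kappa .$$
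Taking $a$ to be a small multiple of $-\omega_\kappa*s_\kappa'$ in (18) gives $\|s_\kappa'\|_2^2\le C_\kappa\mathfrak e/\lambda=o(1/R)$. Hence
$$|s_\kappa(x_0)-\tilde s(x)|\le\kappa\qquad\text{whenever }|x-x_0|\le R.\tag{19}$$

**Step 3: characteristics.** Fix $x_0\in\mathbb R$. Follow the trajectory of $\nu^\perp$ through $(x_0,\frac12)$ in both directions, until it first meets $\partial\Sigma_r$.

This happens in finite time. The trajectory cannot cross the vertical trajectories at large $|x|$. A bounded half-trajectory would produce a closed orbit by the Poincaré–Bendixson theorem, and a closed orbit would enclose a zero of $\nu$.

We obtain a simple arc $\gamma$, to which we attach the following objects:

- $a$ is the length of the $x$-projection of $\gamma$, and $I$ is the open $2\kappa$-neighborhood of that projection.
- $Z$ is the union of the $Z_i$ that meet $\gamma$, and $b$ is the sum of their perimeters.
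- $l=\max\{\mathcal H^1(\gamma\setminus Z),\sqrt{1+a^2}\}$ and $P=2l+a$.
- $\sigma=\inf_I|\tilde s|$.

The horizontal variation of $\gamma\setminus Z$ is at least $a-b$. Its vertical variation is at least $1-2r-2b$, because both halves of $\gamma$ join the midline to $\partial\Sigma_r$. Hence
$$\mathcal H^1(\gamma\setminus Z)\ge l-C(b+\kappa).\tag{20}$$

Prolong $\gamma$ by vertical rays pointing out of $\Sigma_r$. The resulting curve separates the plane. Let $U$ be the side into which $\nu$ points along $\gamma$. The function $1_U$ takes constant values $\beta_-$ and $\beta_+$ to the left and right of the projection of $\gamma$. Set
$$\phi=\zeta(y)\big(1_{U\setminus Z}-\beta(x)\big),\qquad\beta(x)=\beta_-+(\beta_+-\beta_-)\int_{-\infty}^{x-x_0}\omega_\kappa .$$
Here $\zeta$ is a cutoff equal to $1$ on $[-\frac\kappa2,1+\frac\kappa2]$ and to $0$ outside $[-\kappa,1+\kappa]$. Then $|\phi|\le1$, and $\phi$ is supported over the closed $\kappa$-neighborhood of the projection of $\gamma$. By (17),
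$$\mathcal L(\phi)\ge(1-2\kappa)\mathcal H^1(\gamma\setminus Z)-b-4r-|s_\kappa(x_0)|.$$
We have $|s_\kappa(x_0)|\le\sigma+\kappa l$. This follows from (19) if $|I|\le R$, and from $\kappa l\ge1$ otherwise. With (20) we get $\mathcal L(\phi)\ge l-\sigma-C\kappa l-Cb$.

For $|\sigma|\le1$ define
$$k(\sigma)=\tfrac13\big(2-\sqrt{1+3\sigma^2}\big).$$
This function is nonnegative and decreasing in $|\sigma|$, and it satisfies $\sqrt{\sigma^2+k^2}=1-2k$. By Cauchy–Schwarz, $\sigma+ka\le(1-2k)l$, that is, $l-\sigma\ge k(\sigma)P$. Thus, for an absolute constant $C_1$,
$$\mathcal L(\phi)\ge\big(k(\sigma)-C_1\kappa\big)P-Cb.\tag{21}$$

**Step 4: a weighted covering.** Fix $X>0$. No constant below depends on $X$. From the intervals $I$, choose a minimal finite cover $\{I_j\}$ of $[-X,X]$, and index the associated objects by $j$.

By minimality, the multiplicity $N(x)=\sum_j1_{I_j}(x)$ is at most $2$. If $Z_i$ meets $\gamma_j$, its projection lies in $I_j$. Hence
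$$\mathcal B:=\sum_jb_j\le C(\mathcal N+1).$$

Let $\Gamma_j=\partial(U_j\setminus Z^{(j)})\cap\{-2\kappa\le y\le1+2\kappa\}$, where $Z^{(j)}$ is the set $Z$ attached to $\gamma_j$. Let $q_j=\int_{I_j}dx/N$, so that $q_j\le|I_j|\le P_j$.

On $I_j$ we have $2-N=2/N-1$. Projecting to the $x$-axis therefore gives
$$\int_{\gamma_j\setminus Z^{(j)}}(2-N)\,d\mathcal H^1\ge2q_j-a_j-8\kappa-b_j .$$
The rest of $\Gamma_j$ has length at most $b_j+C\kappa$. Consequently
$$\int_{\Gamma_j}N\,d\mathcal H^1\le P_j-2q_j+C(\kappa+b_j).\tag{22}$$

Now put
$$k_j=(k(\sigma_j)-C_1\kappa)_+,\qquad\alpha_j=\frac{8k_jq_j}{P_j},\qquad\phi_*=\sum_j\alpha_j\phi_j,\qquad\mathcal W=8\sum_jk_j^2q_j .$$
Then $\alpha_j\le C$ and $\sum\alpha_j^2P_j\le8\mathcal W$. In particular $\|\phi_*\|_2^2\le C\mathcal W$. From (21), (22) and the inequality $q(P-2q)\le P^2/8$, we obtain
$$\mathcal L(\phi_*)\ge\mathcal W-C\mathcal B,\qquad\sum_j\alpha_j^2\int_{\Gamma_j}N\,d\mathcal H^1\le(1+C\kappa)\mathcal W+C\mathcal B.\tag{23}$$
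Since $\sum_j1_{I_j}/N=1$ on $[-X,X]$, we also have
$$\mathcal W\ge8\int_{-X}^X\big(k(\tilde s)-C_1\kappa\big)_+^2\,dx.\tag{24}$$

**Step 5: the norm of $\phi_*$.** Let $|e|<\kappa$. Then $|T_e\phi_j(p)|\le C|e|/\kappa$ if the segment $[p,p+e]$ misses $\Gamma_j$, and $|T_e\phi_j(p)|\le1+C|e|/\kappa$ otherwise. The number of sets $\Gamma_j$ that the segment meets is at most the value of $N$ at any of its points. Cauchy–Schwarz and the area formula give
$$\|T_e\phi_*\|_2\le\Big(\sum_j\alpha_j^2\int_{\Gamma_j}N\,|e\cdot\mathbf n|\,d\mathcal H^1\Big)^{1/2}+C_\kappa|e|\,\mathcal W^{1/2},\tag{25}$$
where $\mathbf n$ is the normal to $\Gamma_j$. In particular,
$$\|\nabla\varrho_r*\phi_*\|_2^2\le Cr^{-2}\sup_{|e|\le r}\|T_e\phi_*\|_2^2\le C_\kappa(\mathcal W+\mathcal B)/r.$$

Apply (3) to $\varrho_r*\phi_*$. The regions $|e|<r$ and $|e|>\kappa$ contribute at most $C_\kappa(\mathcal W+\mathcal B)$. So does the second term of $\mathcal Q$. For $r<|e|<\kappa$, use (25) and $\int_0^{2\pi}|\cos|=4$. With (23), this gives for large $\Lambda$
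$$\mathcal Q(\phi_*)\le\frac\Lambda\pi\big[(1+C\kappa)\mathcal W+C\mathcal B\big].\tag{26}$$

**Step 6: the long-range field.** Let $\mathcal D=\|\tilde s'\|_2^2$ and $A=\pi^{-1}\ln R$. Define $\psi=a(x)\zeta_R(y)$ by
$$a=-A\,\omega_R*\omega_\kappa*\tilde s',\qquad\zeta_R(y)=\min\Big\{1,\frac{\ln_+(R/|y|)}{\ln(R/2)}\Big\}.$$
Then $\mathcal L(\psi)=A\mathcal D$, $\|a\|_2^2\le A^2\mathcal D$ and $\|a'\|_2^2\le CA^2\mathcal D/R^2$. Radial extension gives $|\zeta_R|_{1/2}^2\le\pi/\ln(R/2)$. Also $\|\zeta_R\|_2^2\le CR/A^2$ and $\|\zeta_R'\|_2^2\le C/A^2$. Therefore
$$\|\nabla\psi\|_2^2\le C\mathcal D,\qquad\mathcal Q(\psi)\le\|a\|_2^2|\zeta_R|_{1/2}^2+|a|_{1/2}^2\|\zeta_R\|_2^2+C\mathcal D\le(A+C)\mathcal D .$$

Insert $\frac\pi\Lambda\phi_*+\psi$ into (18). The cross term in $\mathcal Q$ is at most
$$C\Lambda^{-1}\|\phi_*\|_2\|\nabla\psi\|_2\le C\Lambda^{-1/2}(\mathcal W/\Lambda+\mathcal D).$$
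By (23) and (26),
$$\frac2\lambda S(m)\ge(1-C\kappa)\Big(\frac\pi\Lambda\mathcal W+\frac{\ln R}\pi\mathcal D\Big)-\frac{C\mathcal B}\Lambda\ge2(1-C\kappa)\sqrt{\frac{\ln R}\Lambda\,\mathcal W\mathcal D}-\frac{C(\mathcal N+1)}\Lambda .$$
By (24) and Cauchy–Schwarz, $\sqrt{\mathcal W\mathcal D}\ge\sqrt8\int_{-X}^X(k(\tilde s)-C_1\kappa)_+|\tilde s'|\,dx$. Let $X\to\infty$. Since $\tilde s(\pm\infty)=\mp1$ and $\ln R=(\frac12+o(1))\ln\Lambda$,
$$S(m)\ge\Big(\sqrt8\int_{-1}^1k(\sigma)\,d\sigma-C\kappa\Big)\mathfrak e-C(\mathcal N+1)\frac\lambda\Lambda .$$
Finally, $\int_0^1\sqrt{1+3\sigma^2}\,d\sigma\le\sqrt2$ by Jensen's inequality. Hence
$$\sqrt8\int_{-1}^1k\ge\tfrac83(\sqrt2-1)>1.104 .$$
Choosing $\kappa$ small completes the proof. ∎

## 6. Above the threshold: proof of (B)

Let $\lambda\ge C_0\mu\ln\mu$. For large $\mu$ we then have $\lambda/\Lambda\ge C_0\mu/2$. If $C_0$ and then $W_0$ are chosen large, Proposition 7 gives $\min E\le\mathfrak e$. Proposition 8 therefore applies to every optimal wall, and yields
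$$C(\mathcal N+1)\frac\lambda\Lambda\ge0.1\,\mathfrak e=0.1\,\lambda\sqrt{\frac{\ln\Lambda}{2\Lambda}} .$$
Hence $\mathcal N\ge c_1\sqrt{\Lambda\ln\Lambda}$. This proves (B) and completes the proof of the theorem. ∎
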